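\documentclass[reqno,11pt]{amsart}
\usepackage{a4,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Minami estimates for higher rank perturbations]{Optimal Minami and decorrelation estimates for random Schr\"odinger operators with higher rank perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Minami estimate for generalized Anderson models on $\Z^d$ in which each random variable multiplies a nonnegative potential of arbitrary finite rank, under a covering condition. The main example is the polymer model, whose potential is constant on blocks. In all sufficiently large cubes $\Lambda$, the $n$-th factorial moment of the number of eigenvalues in an interval $I$ is at most $C_n(|I||\Lambda|)^n$. The corresponding product bound holds for any finite family of separated intervals. The estimates are valid in every dimension, at all energies, for any disorder and any bounded background potential, and do not use localization. They give the optimal bound on the minimal level spacing. The proof relates the splitting of eigenvalue clusters to complex solutions $f$ for which $f^2$ is orthogonal to all the single-site potentials, and shows that near solutions of this kind are very improbable.
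\end{abstract}

\maketitle
\tableofcontents

\section{Statement of the problem and results}\label{sec:intro}

This paper concerns the eigenvalues of lattice Schr\"odinger operators in which one random variable controls the potential at several sites. On $\ell^2(\Z^d)$, $d\ge1$, let
\begin{equation}\label{eq:model}
H^\omega=\cL+W+V_\omega,\qquad V_\omega=\sum_{j\in\Z^d}\omega_ju_j,
\end{equation}
where $(\cL f)(x)=-\sum_{a=1}^d\big(f(x+e_a)+f(x-e_a)\big)$ and $W$ is a deterministic real potential. We use the maximum norm on $\Z^d$ and write $\Lambda_R(x)=\{y:|y-x|\le R\}$ and $\Lambda_R=\Lambda_R(0)$. An integer $r\ge1$ and a number $M\ge1$ are fixed throughout.

\medskip\noindent
{\bf Hypothesis 1.} \emph{We have $|W|\le M$, $0\le u_j\le M$, $\supp u_j\subset\Lambda_r(j)$, and $\sum_ju_j\ge1$.}

\medskip\noindent
{\bf Hypothesis 2.} \emph{The $\omega_j$ are independent, take values in $[-M,M]$, and have densities bounded by $M$.}

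\medskip
No periodicity is assumed, and $u_j$ may vanish for most $j$. In the \emph{polymer model} the nonzero $u_j$ are the characteristic functions of the blocks of a partition of $\Z^d$. The blocks may be dimers, cubes, or arbitrary sets of bounded diameter. Model B of Naboko, Nichols and Stolz \cite{NNS}, with a positive profile on each box of a tiling, is also included after rescaling. We write $H_L$ for the restriction $\chi_{\Lambda_L}H^\omega\chi_{\Lambda_L}$ to $\ell^2(\Lambda_L)$, and $X_L(I)$ for the number of its eigenvalues in $I$, counted with multiplicity. We put $(X)_n=X(X-1)\cdots(X-n+1)$.

For the rank one model $u_j=\chi_{\{j\}}$, Minami \cite{Mi} proved that
\begin{equation}\label{eq:minami}
\E\{(X_L(I))_2\}\le C(|I||\Lambda_L|)^2 .
\end{equation}
Higher factorial moments were treated in \cite{BHS,GV,CGK}. This inequality underlies the theory of eigenvalue statistics in the localization regime; see \cite{GK}. Naboko, Nichols and Stolz \cite[section 1.3]{NNS} raised the problem of proving it throughout the spectrum for general Anderson-type models, and ultimately in the continuum. The known proofs break down already for dimers, as Dietlein and Elgart \cite[section 2.3]{DE} explain. The operator $V_\omega$ then has degenerate eigenvalues, so the estimate has to come from its interaction with the kinetic energy.

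Several partial results are available. Tautenhahn and Veseli\'c \cite{TV} proved \eqref{eq:minami} for certain alloy-type models by a change of variables leading to the rank one case. This requires one random variable per site and is impossible for polymers. In dimension one, weaker forms of \eqref{eq:minami} follow from localization \cite{Kl2,Sh}; see also \cite{HN}. For projections of rank $k$, Hislop and Krishna \cite{HK} bounded the probability of having \emph{more than $k$} eigenvalues in $I$. This gives compound Poisson statistics, and they suspected that degeneracies do occur. For continuum models at low energy, Dietlein and Elgart \cite{DE} bounded the probability of two eigenvalues in $I$ by $C_KL^{4d}|I|\,|\log|I||^{-K}$. Decorrelation estimates for two distinct energies were introduced by Klopp \cite{Kl1} for the rank one model. Hislop, Krishna and Shirley \cite{HKS}, whose paper is our starting point, extended them to finite rank. Their bound contains a logarithmic factor and holds for energies in the localization region at distance greater than $4d$.

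\subsection{Minami and decorrelation estimates}

Our main result is that the rank of the perturbations affects only the constants.

\begin{thm}\label{thm:minami}
Assume Hypotheses 1 and 2. For every $n\ge1$ there are $C$ and $L_0$, depending only on $d,r,M,n$, such that for all $L\ge L_0$ and all intervals $I\subset\R$,
\[
\E\{(X_L(I))_n\}\le C\,(|I||\Lambda_L|)^n .
\]
\end{thm}

The right side has the same form as the factorial moments of a Poisson process. In contrast with the rank one case, the restriction $L\ge L_0$ is necessary. Indeed, suppose that $d\ge2$, $L\ge1$, $W=0$, and that $\Lambda_L$ lies inside one block of a polymer model. Then $H_L$ has multiple eigenvalues for every $\omega$, and \eqref{eq:minami} fails.

Theorem \ref{thm:minami} is the case $m=1$ of the following decorrelation estimate.

\begin{thm}\label{thm:main}
Assume Hypotheses 1 and 2. Let $\Delta>0$, let $n_1,\dots,n_m\ge1$, and put $n=n_1+\dots+n_m$. There are $C$ and $L_0$, depending only on $d,r,M,n,\Delta$, such that for all $L\ge L_0$ and all intervals $I_1,\dots,I_m$ at mutual distance at least $\Delta$,
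\begin{equation}\label{eq:main}
\E\Big\{\prod_{g=1}^m(X_L(I_g))_{n_g}\Big\}\le C\prod_{g=1}^m(|I_g||\Lambda_L|)^{n_g}.
\end{equation}
\end{thm}

For $m=2$ and $n_1=n_2=1$, this removes from the polymer estimate of \cite{HKS} the distance $4d$, the logarithm, and the localization assumption. The constants are not explicit, and the proof does not cover continuum models.

We now describe the main technical result. Let $\psi_1,\psi_2$ be real orthonormal eigenfunctions with the same eigenvalue. The perturbation $u_j$ fails to split this pair at first order exactly when
\[
\sum_xu_j(x)\big(\psi_1(x)+i\psi_2(x)\big)^2=0 .
\]
Note that the square is taken without an absolute value. For $f=(f_1,\dots,f_m):\Z^d\to\C^m$ we therefore define
\begin{equation}\label{eq:Phi}
\Phi_j(f):=\sum_{g=1}^m\sum_xu_j(x)f_g(x)^2,
\end{equation}
and we call $f$ \emph{isotropic} if all the $\Phi_j(f)$ vanish. Let $M_1:=2d+M+M^2(2r+1)^d$, so that $\|H^\omega\|\le M_1$, and let
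\[
\cE:=\{E\in[-M_1,M_1]^m:\ |E_g-E_h|\ge\Delta\text{ for }g\ne h\}.
\]
For $E\in\cE$, we write $(H^\omega-E)f$ for the function with components $(H^\omega-E_g)f_g$.

Isotropic solutions of $(H^\omega-E)f=0$ can exist for special $\omega$. For instance, suitable plane waves are isotropic for the dimer model with constant potential. We measure the distance from this situation as follows. Given an integer $R>r$ and $0<\varepsilon<1$, set
\begin{equation}\label{eq:delta}
\delta_x(\omega):=\min_{E,f}\ \max\Big\{\max_{y\in\Lambda_{R-1}(x)}|((H^\omega-E)f)(y)|,\ \max_{j\in\Lambda_{R-r}(x)}|\Phi_j(f)|\Big\}.
\end{equation}
The minimum is over $E\in\cE$ and over $f:\Lambda_R(x)\to\C^m$ with $|f|\le1$ everywhere and $|f(x)|\ge\varepsilon$. The function $\delta_x$ depends only on the $\omega_j$ with $j\in\Lambda_{R+r}(x)$.

\begin{pr}\label{prop:key}
For every $K$ there is an $R$ such that, for every $0<\varepsilon<1$, all $x$ and all $\delta>0$,
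\[
\operatorname{Leb}\{\omega\in[-M,M]^{\Lambda_{R+r}(x)}:\ \delta_x(\omega)\le\delta\}\le C\delta^K .
\]
Here $R$ depends only on $d,r,M,m,\Delta,K$, and $C$ depends in addition on $\varepsilon$.
\end{pr}

The reason is that a solution in $\Lambda_R$ is determined by $O(R^{d-1})$ numbers, while isotropy imposes about $R^d$ conditions. The proposition concerns all local solutions at once. It is therefore unaffected by the operator outside $\Lambda_R(x)$, which is why we do not need localization.

Some of the ideas have precedents. Independence of eigenvalue gradients is the basis of \cite{Kl1,HKS}. Aizenman and Warzel \cite{AW} combined a change of variables with B\'ezout's theorem to study joint distributions of levels. First order splitting of clusters and sublevel estimates for analytic functions are used in \cite{DE}, and the random environment is used to lift degeneracies in \cite{NNS}. The comparison of boundary data with volume goes back to \cite{DS}; see also \cite{BK}. Playing the size of a net against a product of small probabilities is familiar from random matrix theory \cite{RV}.

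\subsection{Contents}

In section \ref{sec:cauchy}, we solve the eigenvalue equation layer by layer and show that a bounded number of the random variables can destroy isotropy. Proposition \ref{prop:key} is proved in section \ref{sec:key}, and Theorem \ref{thm:main} in section \ref{sec:main}. Section \ref{sec:spacing} contains the consequences for level spacing and local statistics. In section \ref{sec:matrix}, we determine when the Minami estimate holds for the matrix-valued models of \cite{HKS,NNS}. All constants may depend on $d,r,M,m,n,\Delta$, but not on the particular $W$ and $u_j$.

\section{Estimates on solutions of the Cauchy problem}\label{sec:cauchy}

\subsection{The recursion}

Write $x=(t,y)$ with $t=x_1$ and $y=(x_2,\dots,x_d)$, and call $\{x_1=t\}$ the layer $t$. With $q_g:=W+V_\omega-E_g$, the equation $(H^\omega-E)f=0$ at $x$ reads
\begin{equation}\label{eq:rec}
f_g(x+e_1)=q_g(x)f_g(x)-f_g(x-e_1)-\sum_{a=2}^d\big(f_g(x+e_a)+f_g(x-e_a)\big).
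\end{equation}
By \emph{data} we mean a $\C^m$-valued function $\varphi$ on the layers $-1$ and $0$. Its \emph{solution} is the unique extension $f$ to $\{t\ge-1\}$ satisfying \eqref{eq:rec} for $x_1\ge0$. The value $f(t,y)$, for $t\ge1$, is linear in the data and is a polynomial of degree at most $t$ in the potential. It involves only sites $(t',y')$ with $t'<t$ and $|y'-y|\le t$. In particular, the solution is defined for arbitrary real $\omega_j$. The recursion can also be run backwards, so a nonzero solution does not vanish on two consecutive layers.

We will also use the following elementary inequality, often called the cone property \cite{LZ}. Suppose that all $|\omega_j|\le M$, let $e$ be one of the vectors $\pm e_a$, and let $f$ be any function. Solving the expression for $((H^\omega-E)f)(x+e)$ for $f(x)$, we find a site $x'$ with
\begin{equation}\label{eq:cone}
|f(x)|\le C_0|f(x')|+|((H^\omega-E)f)(x+e)|,\qquad C_0:=2M_1+2d .
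\end{equation}
The site $x'$ is one or two steps ahead of $x$ in the direction $e$, and its other coordinates differ from those of $x$ by at most one. The same holds for $H_L$, with $x'\in\Lambda_L$, provided that $x,x+e\in\Lambda_L$.

\subsection{Data of finite support}

The potentials $u_j$ with $j_1\ge r$ are supported in $\{t\ge0\}$. Fix $W$, the $u_j$, a point $E\in\cE$, and the $\omega_j$ with $j_1<r$. We say that the data $\varphi$ are \emph{persistently isotropic} if their solution satisfies $\Phi_j(f)=0$ for all $j$ with $j_1\ge r$ and for all real values of $(\omega_i)_{i_1\ge r}$.

\begin{lemma}\label{lem:finite}
Persistently isotropic data of finite support are zero.
\end{lemma}

\begin{proof}
Let $\varphi\ne0$ have finite support, and label the energies so that $E_1<\dots<E_m$. We will find $\omega$ and $j$ such that $\sum_gf_g(x)^2$ lies in one open half-plane bounded by a line through $0$, for all $x\in\supp u_j\neq\emptyset$. Since $u_j\ge0$, this gives $\Phi_j(f)\ne0$.

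\smallskip\noindent
1. Put $\omega_j=s$ for all $j_1\ge r$, where $s\ge M+M_1+1$. By Hypothesis 1 there are $Q<\infty$ and $0<\kappa<1$ such that, on the layers $t\ge2r$,
\begin{equation}\label{eq:order}
1\le q_g\le Q,\qquad q_h\le\kappa\,q_g\quad\text{for }h>g .
\end{equation}
We assume that $d\ge2$ until step 5.

Each layer of $f$ has finite support. Let $Z(t)$ be the maximum of $|x_2|$ over the support of $f$ in the layer $t$, with $\max\emptyset=-\infty$. There is a $t_0>2r$ with $Z(t_0)\ge\max\{Z(t_0-1),0\}$. Indeed, if a layer $t\ge2r$ vanishes, we take the next one. Otherwise the $Z(t)$ are nonnegative integers and cannot decrease strictly forever.

After a reflection of $x_2$ if necessary, the lexicographically largest point of the support in the layer $t_0$ has second coordinate $Z(t_0)$. We move the origin to this point. Then $\alpha:=f(0)\ne0$, the bounds \eqref{eq:order} hold for $t\ge0$, and $f$ vanishes at the sites of the layer $-1$ with $x_2>0$.

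Define $\sigma(0,y):=f(0,y)$ and $\sigma(1,y):=-f(-1,y)$, and let $\sigma=0$ on the other layers. The set $\supp\sigma$ is finite. For each of its points $z\ne0$, the vector
\[
\pi(z):=(z_2-z_1,z_3,\dots,z_d)
\]
is lexicographically negative. Iterating \eqref{eq:rec}, we obtain
\begin{equation}\label{eq:paths}
f_g(x)=\sum_z\sigma_g(z)\Gamma_g(z,x),\qquad x_1\ge0 .
\end{equation}
Here $\Gamma_g(z,x)$ is the total weight of the paths from $z$ to $x$ with steps $e_1$, $e_1\pm e_a$ ($a\ge2$) and $2e_1$. The weight of a path is the product of the weights of its steps. A step $e_1$ has the weight $q_g$ at its starting point, and every other step has the weight $-1$.

\smallskip\noindent
2. Call $k(x):=x_1-x_2-\dots-x_d$ the depth of $x$. Fix an integer $D\ge2$ larger than $|\pi(z)|$ for all $z\in\supp\sigma$. We let $\tau\to\infty$ through the integers and consider sites with
\begin{equation}\label{eq:regime}
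0\le k(x)=O(1),\qquad x_a=\tau^{D^{d-a}}+O(1)\quad(a=2,\dots,d).
\end{equation}
Then $x_1/x_2\to1$. A step $e_1+e_a$ preserves the depth, a step $e_1$ raises it by one, and the remaining steps raise it by two. A path from $0$ to $x$ thus has weight at most $Q^k$ in modulus, where $k=k(x)$.

Call a path \emph{direct} if it uses only the steps $e_1$ and $e_1+e_a$. The number of direct paths from $0$ to $x$ is
\[
P(x):=\frac{x_1!}{k!\,x_2!\cdots x_d!}.
\]
The number of paths with $\nu_1$ steps $2e_1$ and $\nu_a$ steps $e_1-e_a$, where $2|\nu|_1\le k$, is
\[
\frac{(x_1-\nu_1)!}{(k-2|\nu|_1)!\,\nu_1!\,\prod_{a\ge2}\nu_a!\,(x_a+\nu_a)!}.
\]
This is $o(P(x))$ if $\nu\ne0$. Hence
\[
\Gamma_g(0,x)=(-1)^{x_2+\dots+x_d}\,\Pi_g(x)+o(P(x)),
\]
where $\Pi_g(x)$ is a sum, over the direct paths, of products of exactly $k$ values of $q_g$. By \eqref{eq:order},
\begin{equation}\label{eq:Pi}
\Pi_g(x)\ge P(x),\qquad \Pi_h(x)\le\kappa^{k}\,\Pi_g(x)\quad\text{for }h>g .
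\end{equation}

\smallskip\noindent
3. Let $z\ne0$ belong to $\supp\sigma$. If $k(x-z)<0$, then $\Gamma_g(z,x)=0$. Otherwise the same count gives
\[
|\Gamma_g(z,x)|=O(P(x-z))=O\big(P(x)\,x_2^{z_2-z_1}x_3^{z_3}\cdots x_d^{z_d}\big)=o(P(x)).
\]
The last step follows from \eqref{eq:regime}, since $\pi(z)$ is lexicographically negative and $D>|\pi(z)|$.

\smallskip\noindent
4. Let $g_0$ be the smallest index with $\alpha_{g_0}\ne0$. Steps 2 and 3, with \eqref{eq:paths} and \eqref{eq:Pi}, give
\[
\Big|\,\Pi_{g_0}(x)^{-2}\sum_gf_g(x)^2-\alpha_{g_0}^2\Big|\le|\alpha|^2\kappa^{2k(x)}+o(1).
\]
Choose $k_0$ with $|\alpha|^2\kappa^{2k_0}\le|\alpha_{g_0}|^2/2$. Take the site $x^\tau$ of depth $k_0+2rd$ with $x^\tau_a=\tau^{D^{d-a}}$ for $a\ge2$, and an index $j$ with $u_j(x^\tau)>0$. All sites of $\supp u_j$ satisfy \eqref{eq:regime} and have depth between $k_0$ and $k_0+4rd$. For large $\tau$, the real part of $\alpha_{g_0}^{-2}\sum_gf_g(x)^2$ is therefore positive on $\supp u_j$, as required.

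\smallskip\noindent
5. Finally, let $d=1$ and take $s$ large. Let $p_g$ solve \eqref{eq:rec} for $t\ge2r$, with $p_g(2r-1)=0$ and $p_g(2r)=1$. The ratios $\rho_g(t)=p_g(t+1)/p_g(t)$ satisfy $\rho_g(2r)=q_g(2r)$ and $\rho_g(t)=q_g(t)-1/\rho_g(t-1)$. By induction, $s/2\le\rho_g\le Q$, and $\rho_h\le\rho_g-(1-\kappa)$ for $h>g$. Thus $p_g(t)\to\infty$, and $p_h(t)/p_g(t)\to0$ for $h>g$.

Constancy of the Wronskian shows that the increments of $f_g/p_g$ are $-f_g(2r-1)/(p_g(t)p_g(t+1))$. So $f_g/p_g$ has a limit $\alpha_g(s)$, and
\[
|f_g(t)-\alpha_g(s)p_g(t)|\le2|f_g(2r-1)|/p_g(t+1).
\]
For fixed $t\ge4r$ the right side tends to $0$ as $s\to\infty$. If $\alpha(s)$ were zero for all large $s$, then $f(t)$, a polynomial in $s$, would vanish for all $t\ge4r$. This contradicts $\varphi\ne0$. We fix a large $s$ with $\alpha(s)\ne0$ and define $g_0$ as before. Then $\sum_gf_g(t)^2=(\alpha_{g_0}^2+o(1))p_{g_0}(t)^2$ as $t\to\infty$, which completes the proof.
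\end{proof}

\subsection{Reduction to finitely many random variables}

Let $F_\ell:=\{j\in\Lambda_\ell:\ j_1\ge r\}$. In the next lemma the data are arbitrary.

\begin{lemma}\label{lem:ell}
There is an $\ell$ with the following property. Assume Hypothesis 1, let $E\in\cE$, and fix $\omega_j\in[-M,M]$ for $j\notin F_\ell$. Let $f$ be the solution with data $\varphi$. If every $\Phi_j(f)$, $j\in F_\ell$, vanishes identically as a polynomial in $(\omega_i)_{i\in F_\ell}$, then $\varphi(0)=0$.
\end{lemma}

\begin{proof}
1. Suppose that there is a counterexample for every large $\ell$, and consider one of them. Let $f^0$ be the solution when $\omega_j=0$ for all $j\in F_\ell$, and let $H^0$ be the corresponding operator. Since $\varphi(0)\ne0$, the backward recursion provides $x\in\Lambda_{2r+1}$ with $x_1\in\{2r,2r+1\}$ and $f^0(x)\ne0$. Choose $i$ with $u_i(x)>0$. Then $i\in F_{3r+1}$ and $\supp u_i\subset\Lambda_{4r+1}$.

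Let $f^s$ be the solution obtained by changing $\omega_i$ to $s$, and put $T:=4r+3$. We claim that $f^s$ depends on $s$ somewhere in the layers $T-1$ and $T$. The derivative $w=\partial_sf^s|_{s=0}$ vanishes for $t\le0$, has finite support in each layer, and solves $(H^0-E)w=-u_if^0$. If the claim failed, $w$ would vanish for $t\ge T-1$ and so would have finite support. Summation by parts would then give
\[
\sum_zu_i(z)|f^0(z)|^2=-\langle f^0,(H^0-E)w\rangle=-\langle(H^0-E)f^0,w\rangle=0,
\]
contrary to the choice of $i$.

\smallskip\noindent
2. The restriction of $f^s$ to the layers $T-1$ and $T$ is thus a polynomial in $s$ of some degree $p\ge1$. Its leading coefficient $\psi$ is nonzero. Like $f^s-f^0$ on these layers, it is supported in $\{|y|\le2T\}$.

We now free the variables $\omega_j$ with $j\in F_\ell$ and $j_1\ge T+r$. They do not affect the solution for $t\le T$, and $s$ does not affect the potential for $t\ge T$. For such $j$, the coefficient of $s^{2p}$ in $\Phi_j(f^s)$ is therefore $\Phi_j$ of the solution that starts from $\psi$. By assumption it vanishes identically.

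We translate by $-Te_1$ and normalize. We obtain potentials satisfying Hypothesis 1, and data $\psi$ of norm one supported in a set independent of $\ell$. Their solution has $\Phi_j=0$ for $j\in F_{\ell-T}$, identically in the variables indexed by $F_{\ell-T}$. The other variables are fixed in $[-M,M]$.

\smallskip\noindent
3. Let $\ell\to\infty$ along a subsequence for which $\psi$, $E$, $W$, the $u_j$, and the $\omega_j$ with $j_1<r$ converge pointwise. Hypothesis 1 is preserved, and each $\Phi_j$ is a polynomial in finitely many of the parameters. The limiting data are nonzero, finitely supported and persistently isotropic. This contradicts Lemma \ref{lem:finite}.
\end{proof}

\subsection{A sublevel estimate}

We fix this $\ell$ and put $F:=F_\ell$ and $\ell_1:=2(\ell+r)$. The polynomials $\Phi_j(f)$, $j\in F$, have degree at most $\ell_1$ in $\omega_F=(\omega_j)_{j\in F}$. They involve only the data and the potentials in $\Lambda_{\ell_1}$.

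\begin{lemma}\label{lem:sublevel}
There are constants $N\ge1$, $\theta>0$ and $C$ with the following property. In the setting of Lemma \ref{lem:ell}, suppose that $|\varphi|\le2$ in $\Lambda_{\ell_1}$ and $\varphi(0)\neq0$. Then, for all $\gamma>0$,
\[
\operatorname{Leb}\Big\{\omega_F\in[-M,M]^F:\ \max_{j\in F}|\Phi_j(f)|\le\gamma\Big\}\le C\big(\gamma\,|\varphi(0)|^{-N}\big)^\theta .
\]
\end{lemma}

\begin{proof}
The relevant parameters are $E$, the restrictions of $\varphi$, $W$ and the $u_j$ to $\Lambda_{\ell_1}$, and the $\omega_j$ with $j\in\Lambda_{\ell_1+r}\setminus F$. Imposing Hypothesis 1 on $\Lambda_{\ell_1}$, we obtain a compact semialgebraic parameter set. Each of its points comes from potentials satisfying Hypothesis 1 everywhere: outside $\Lambda_{\ell_1}$, put $W=0$ and $u_j=\chi_{\Lambda_r(j)}$.

Let $A$ be the largest modulus of a coefficient of the polynomials $\Phi_j(f)$, $j\in F$. The functions $A$ and $|\varphi(0)|$ are continuous and semialgebraic on the parameter set. By Lemma \ref{lem:ell}, the second vanishes wherever the first does. The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} then gives $A\ge c|\varphi(0)|^N$.

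Hence the real or the imaginary part of some $\Phi_j(f)$ is a real polynomial $p$ of degree at most $\ell_1$ with $\max|p|\ge c|\varphi(0)|^N$ on the cube. The Remez inequality of Brudnyi and Ganzburg \cite{BG} bounds the measure of $\{|p|\le\gamma\}$ in the cube by $C(\gamma/\max|p|)^{1/\ell_1}$. This proves the lemma with $\theta=1/\ell_1$.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

We may take $x=0$ and assume that $\delta$ is small in terms of $R$ and $\varepsilon$. Let $R=16db$, where $b\ge\ell_1$ is a large integer, and put $\beta:=1/(2N)$. In this section $C$ may depend on $R$ and $\varepsilon$, whereas $c_1$ and $c_2$ do not. Suppose that $\delta_0(\omega)\le\delta$, and let $(E,f)$ be a minimizer in \eqref{eq:delta}.

\subsection{Choice of a threshold and a shell}

A lattice solution may be very small on most of $\Lambda_R$, and isotropy gives no information there. We therefore count only the sites where $f$ exceeds a threshold, both in the interior and on the boundary. For $i=0,\dots,2d$, let
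\[
\rho_i:=R-4bi,\qquad S_i:=\{z\in\Lambda_{\rho_i}:\ |f(z)|\ge\delta^{\beta^i}\}.
\]
These sets decrease with $i$, and $\rho_{2d}=R/2$. Starting at the origin, apply \eqref{eq:cone} $R/4$ times with $e=e_1$. For small $\delta$, this gives $R/4$ distinct sites of $\Lambda_{R/2}$ where $|f|\ge\varepsilon C_0^{-R}/2$. Consequently,
\[
R/4\le|S_{2d}|\le\dots\le|S_0|\le(2R+1)^d ,
\]
and there is an $i<2d$ with $|S_i|\le(2R+1)^{1/2}|S_{i+1}|$.

The $b$ shells $\Lambda_\rho\setminus\Lambda_{\rho-2}$ with $\rho=\rho_i,\rho_i-2,\dots,\rho_i-2(b-1)$ are disjoint. One of them, which we call $\Xi$, contains at most $|S_i|/b$ points of $S_i$. Put
\[
B:=S_i\cap\Xi,\qquad S:=S_{i+1},\qquad\gamma:=\delta^{\beta^i}.
\]
Then $\Lambda_{\ell_1}(z)\subset\Lambda_{\rho-2}$ for $z\in S$, and
\begin{gather}
|S|\ge R/4,\qquad|B|\le c_1R^{-1/2}|S|,\label{eq:count}\\
|f|\ge\gamma^\beta\ \text{ on }S,\qquad|f|<\gamma\ \text{ on }\Xi\setminus B.\label{eq:sizes}
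\end{gather}
The number of possible $(i,\rho,B,S)$ is bounded in terms of $R$. It suffices to fix one of them and to estimate the measure of the set of $\omega$ that lead to it.

\subsection{Discretization of the boundary values}

Choose a $\gamma$-net in the unit ball of $\C^m$ and a $\gamma$-net in $\cE$, with at most $C\gamma^{-2m}$ and $C\gamma^{-m}$ points respectively. Consider the pairs $(\tilde\varphi,\tilde E)$ in which $\tilde E$ belongs to the second net, and $\tilde\varphi:\Xi\to\C^m$ takes values in the first net on $B$ and vanishes on $\Xi\setminus B$. Their number is at most
\begin{equation}\label{eq:net}
C\gamma^{-2m|B|-m}.
\end{equation}

For each pair and \emph{every} $\omega$, define $\tilde f_\omega$ on $\Lambda_\rho$ as follows. On $\Xi$ it equals $\tilde\varphi$. At the sites $z\in\Lambda_{\rho-2}$, taken in the order of increasing $z_1$, it is given by \eqref{eq:rec} with $x=z-e_1$ and with the energies $\tilde E$. For $z\in S$, let $\Omega_z$ be the set of $\omega$ such that
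\begin{enumerate}
\item $|\tilde f_\omega|\le2$ on the layers $z_1-1$ and $z_1$ of $\Lambda_{\ell_1}(z)$, and $|\tilde f_\omega(z)|\ge\gamma^\beta/2$;
\item $|\Phi_j(\tilde f_\omega)|\le C\gamma$ for all $j\in z+F$.
\end{enumerate}

We return to the original $\omega$ and $(E,f)$. By \eqref{eq:sizes}, some pair $(\tilde\varphi,\tilde E)$ approximates $(f|_\Xi,E)$ within $\gamma$. The function $f$ satisfies \eqref{eq:rec} up to an error $\delta\le\gamma$, so induction over the layers gives $|\tilde f_\omega-f|\le C\gamma$ on $\Lambda_\rho$. For this pair, and for a suitable constant in (2), it follows that $\omega\in\bigcap_{z\in S}\Omega_z$.

\subsection{Estimate of the joint probability}

Fix $(\tilde\varphi,\tilde E)$. Choose $S'\subset S$ with $|S'|\ge c_2|S|$ such that the cubes $\Lambda_{\ell_1}(z)$, $z\in S'$, are disjoint. Order $S'$ so that $z_1$ is nondecreasing.

The variables $\omega_{z+F}$ change the potential only in $\Lambda_{\ell_1}(z)\cap\{x_1\ge z_1\}$. Condition (1) at $z$ depends only on the potential in $\{x_1<z_1\}$. Condition (2) depends, in addition, only on the potential in $\Lambda_{\ell_1}(z)$. Hence $\Omega_z$ does not depend on $\omega_{z'+F}$ for any later $z'\in S'$. Moreover, the values of $\tilde f_\omega$ in (1) do not depend on $\omega_{z+F}$.

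We apply Lemma \ref{lem:sublevel}, translated to $z$, with these values as the data. When all other variables are fixed, the section of $\Omega_z$ in the variables $\omega_{z+F}$ has measure at most $C\gamma^{(1-\beta N)\theta}=C\gamma^{\theta/2}$. Integrating over the blocks $\omega_{z+F}$ from the last to the first, we obtain
\[
\operatorname{Leb}\Big(\bigcap_{z\in S'}\Omega_z\Big)\le C\gamma^{c_2\theta|S|/2}.
\]

It remains to multiply by \eqref{eq:net}. By \eqref{eq:count}, for large $R$,
\[
c_2\theta|S|/2-2m|B|-m\ge c_2\theta|S|/4\ge c_2\theta R/16 .
\]
Since $\gamma\le\delta^{\beta^{2d}}$, the proposition follows once $\beta^{2d}c_2\theta R/16\ge K$. This choice of $R$ does not depend on $\varepsilon$. \qed

\section{Bounds on factorial moments: Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix the $R$ given by Proposition \ref{prop:key} for $K=3n+1$. Let $L\ge2^{d+1}R$, and write $\Lambda=\Lambda_L$. Functions on $\Lambda$ are extended by zero. We regard spaces of complex matrices as real Euclidean spaces with the Hilbert--Schmidt norm $\|\cdot\|_2$. In such a space, $|T_1\wedge\dots\wedge T_\nu|$ is the $\nu$-dimensional volume of the parallelepiped spanned by $T_1,\dots,T_\nu$. It equals one if $\nu=0$.

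\subsection{A lower bound for approximate eigenfunctions}

We first observe that there is a $C_1\ge1$ such that, for all $f:\Lambda\to\C^m$ and $E\in\cE$,
\begin{equation}\label{eq:interior}
\|f\|^2\le C_1\Big(\sum_{x\in\Lambda_{L-R}}|f(x)|^2+\|(H_L-E)f\|^2\Big).
\end{equation}
To see this, start at any $x\in\Lambda$. For $a=1,\dots,d$ in turn, apply \eqref{eq:cone} $2^{d-a}R$ times in the direction $\pm e_a$ that points towards the hyperplane $x_a=0$ at the start of that stage. If $x_a=0$, use either direction. After stage $a$, the $a$-th coordinate has modulus at most $L-2^{d-a}R$. The later stages change it by at most $(2^{d-a}-1)R$. We thus end in $\Lambda_{L-R}$, within a bounded distance of $x$. Squaring the resulting inequality and summing over $x$ gives \eqref{eq:interior}.

We now fix $\varepsilon$ in \eqref{eq:delta} by $\varepsilon^{-2}=8C_1(2R+1)^d$, and define the random weights
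\[
a_j:=2C_1+\sum_{x\in\Lambda_R(j)}\delta_x^{-1},\qquad a_*:=\max_{j\in\Lambda}a_j .
\]
They are almost surely finite.

\begin{lemma}\label{lem:weights}
For every $j$ and every set $J$ of at most $n$ indices,
\[
\E\Big\{\sup_{\omega_J\in[-M,M]^J}a_j^{2n}\Big\}\le C .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:delta}, $|\delta_x(\omega)-\delta_x(\omega')|\le\|V_\omega-V_{\omega'}\|_\infty$. If $\min_{\omega_J}\delta_x\le\delta\le1$, then $\delta_x\le C\delta$ on a set of $\omega_J$ of Lebesgue measure at least $\delta^n$. Proposition \ref{prop:key}, Fubini's theorem and Hypothesis 2 give
\[
\P\{\min_{\omega_J}\delta_x\le\delta\}\le C\delta^{K-n}=C\delta^{2n+1}.
\]
The moment bound follows.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $E\in\cE$ and $0<\eta<1/a_*$. If $\|(H_L-E)f\|\le\eta\|f\|$, then
\[
\sum_{j\in\Lambda}a_j|\Phi_j(f)|\ge\frac{\|f\|^2}{4C_1}.
\]
\end{lemma}

\begin{proof}
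Let $\|f\|=1$. Since $C_1\eta^2\le1/2$, inequality \eqref{eq:interior} gives $\sum_{x\in\Lambda_{L-R}}|f(x)|^2\ge1/(2C_1)$. For $x\in\Lambda_{L-R}$, define $\mu_x\ge0$ by
\[
\mu_x^2:=\sum_{y\in\Lambda_R(x)}\big(|f(y)|^2+\eta^{-2}|((H_L-E)f)(y)|^2\big).
\]
Then $\sum_x\mu_x^2\le2(2R+1)^d$. The sites with $|f(x)|\le\varepsilon\mu_x$ contribute at most $1/(4C_1)$ to $\sum_{x\in\Lambda_{L-R}}|f(x)|^2$, so the others contribute at least $1/(4C_1)$.

At each of the other sites, $f/\mu_x$ is admissible in \eqref{eq:delta}. The first term of the maximum there is at most $\eta<\delta_x$, so the second is at least $\delta_x$. This means that
\[
|f(x)|^2\le\mu_x^2\le\delta_x^{-1}\sum_{j\in\Lambda_{R-r}(x)}|\Phi_j(f)| .
\]
Summing over these sites proves the lemma.
\end{proof}

\subsection{Splitting of eigenvalue clusters}

We may assume that each $I_g$ contains a point $E_g\in[-M_1,M_1]$, since otherwise the left side of \eqref{eq:main} vanishes. Then $E\in\cE$. Choose numbers $\eta_g>|I_g|$, and label the intervals so that $\eta_1\le\dots\le\eta_m$. Put $X_g:=X_L(I_g)$ and $z_g:=E_g+i\eta_g$. For $0\le p\le m$, let $\nu_p:=n_1+\dots+n_p$ and
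\[
\Psi_p(\omega):=\bigoplus_{g\le p}\eta_g(H_L-z_g)^{-1}.
\]
For $\bj=(j_1,\dots,j_{\nu_p})\in\Lambda^{\nu_p}$, whose entries are now lattice points, we write
\[
J_{p,\bj}:=\big|\partial_{\omega_{j_1}}\Psi_p\wedge\dots\wedge\partial_{\omega_{j_{\nu_p}}}\Psi_p\big|,\qquad a_\bj:=a_{j_1}\cdots a_{j_{\nu_p}}.
\]

\begin{lemma}\label{lem:wedge}
If $p\ge1$ and $\eta_pa_*<1$, then
\[
\prod_{g\le p}(X_g)_{n_g}\le C\prod_{g\le p}\eta_g^{n_g}\sum_{\bj\in\Lambda^{\nu_p}}a_\bj J_{p,\bj}.
\]
\end{lemma}

\begin{proof}
1. We may assume that $X_g\ge n_g$ for $g\le p$. Let $\psi_{g,k}$, $k=1,\dots,X_g$, be real orthonormal eigenfunctions of $H_L$ with eigenvalues $\lambda_{g,k}\in I_g$. Define the block diagonal matrices
\[
T_j:=\bigoplus_{g\le p}\eta_g^{-1}\big(\langle\psi_{g,k},u_j\psi_{g,l}\rangle\big)_{k,l=1}^{X_g}.
\]
Their rank is at most $\varrho:=m(2r+1)^d$. The matrix element of the $g$-th block of $\partial_{\omega_j}\Psi_p$ between $\psi_{g,k}$ and $\psi_{g,l}$ is
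\[
-\frac{\eta_g\langle\psi_{g,k},u_j\psi_{g,l}\rangle}{(\lambda_{g,k}-z_g)(\lambda_{g,l}-z_g)},
\]
and the denominator has modulus at most $2\eta_g^2$. So $T_j$ is the image of $\partial_{\omega_j}\Psi_p$ under a linear map of norm at most $2$ that does not depend on $j$. Therefore
\begin{equation}\label{eq:compare}
|T_{j_1}\wedge\dots\wedge T_{j_{\nu_p}}|\le2^nJ_{p,\bj}.
\end{equation}

\smallskip\noindent
2. Let $s=\nu_{g-1}+i$, where $g\le p$ and $0\le i<n_g$. Let $\mathcal V$ be the real span of any $s$ matrices $T_{j_1},\dots,T_{j_s}$. We claim that
\begin{equation}\label{eq:dist}
\sum_{j\in\Lambda}a_j\dist(T_j,\mathcal V)\ge c\,\frac{X_g-i}{\eta_g}.
\end{equation}
The complex vectors supported in the first $g$ blocks form a space of dimension $X_1+\dots+X_g\ge s+X_g-i$. Any $s$ quadratic forms have a common nontrivial zero in every complex subspace of dimension greater than $s$, by the projective dimension theorem. Passing repeatedly to orthogonal complements, we find an orthonormal system $\mathcal O$ of $X_g-i$ vectors in this space such that
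\[
v^{\mathsf T}Tv=0\qquad\text{for all }v\in\mathcal O,\ T\in\mathcal V .
\]
Here $v^{\mathsf T}$ is the transpose, without complex conjugation.

For $v\in\mathcal O$, put $f_h:=\eta_h^{-1/2}\sum_kv_{h,k}\psi_{h,k}$ for $h\le g$, and $f_h:=0$ for $h>g$. Then
\[
\Phi_j(f)=v^{\mathsf T}T_jv,\qquad\|f\|^2\ge\eta_g^{-1},\qquad\|(H_L-E)f\|\le\eta_g\|f\|.
\]
Lemma \ref{lem:lower} gives $\sum_ja_j|v^{\mathsf T}T_jv|\ge1/(4C_1\eta_g)$.

On the other hand, $T_j-T$ has rank at most $n\varrho$ for $T\in\mathcal V$. Both $\mathcal O$ and its complex conjugate are orthonormal, so in terms of the trace norm,
\[
\sum_{v\in\mathcal O}|v^{\mathsf T}T_jv|=\sum_{v\in\mathcal O}|\langle\bar v,(T_j-T)v\rangle|\le\|T_j-T\|_1\le\sqrt{n\varrho}\,\|T_j-T\|_2 .
\]
We minimize over $T$, multiply by $a_j$ and sum over $j$. This proves \eqref{eq:dist}.

\smallskip\noindent
3. Adding the vector $T_j$ to $T_{j_1},\dots,T_{j_s}$ multiplies their volume by $\dist(T_j,\mathcal V)$. We sum over the entries of $\bj$ from the last to the first, using \eqref{eq:dist} each time, and obtain
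\[
\sum_\bj a_\bj|T_{j_1}\wedge\dots\wedge T_{j_{\nu_p}}|\ge c^{\nu_p}\prod_{g\le p}\frac{(X_g)_{n_g}}{\eta_g^{n_g}}.
\]
Together with \eqref{eq:compare}, this proves the lemma.
\end{proof}

\subsection{An averaging estimate}

The next lemma replaces spectral averaging.

\begin{lemma}\label{lem:area}
Let $p\ge1$, and let the entries of $\bj\in\Lambda^{\nu_p}$ be distinct. Uniformly in $L$, in the $z_g$, and in the other random variables,
\[
\int_{\R^{\nu_p}}J_{p,\bj}\,d\omega_\bj\le C .
\]
\end{lemma}

\begin{proof}
Write $\nu=\nu_p$. Let $Y\subset\Lambda$ be the union of the supports of $u_{j_1},\dots,u_{j_\nu}$ in $\Lambda$, so that $|Y|\le n(2r+1)^d$. Let $\chi:\ell^2(\Lambda)\to\ell^2(Y)$ be the restriction map, and regard $U=\sum_l\omega_{j_l}u_{j_l}$ as a matrix on $\ell^2(Y)$. Let $G_g$ be the resolvent at $z_g$ when $\omega_\bj=0$. Then
\[
(H_L-z_g)^{-1}-G_g=-G_g\chi^*\,U(1+\chi G_g\chi^*U)^{-1}\chi G_g .
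\]
The polynomial $D_g=\det(1+\chi G_g\chi^*U)=\det((H_L-z_g)G_g)$ has degree at most $|Y|$ in $\omega_\bj$ and has no real zeros.

It follows that $\Psi_p-\Psi_p|_{\omega_\bj=0}$ stays in a fixed real vector space of dimension at most $k:=2m|Y|$. Its coordinates in an orthonormal basis of that space are quotients of real polynomials of degree at most $k$, with the common denominator $\prod_g|D_g|^2$. Its rank is at most $m|Y|$ and its operator norm is at most $2$. Hence the coordinates are bounded by $2\sqrt k$.

By the Cauchy--Binet formula, $J_{p,\bj}$ is at most the sum of $|\det\Theta'|$ over the maps $\Theta:\R^\nu\to\R^\nu$ formed by $\nu$ of these coordinates. A point where $\Theta=w$ and $\det\Theta'\ne0$ is a nondegenerate solution of $\nu$ polynomial equations of degree at most $k$. By B\'ezout's theorem, there are at most $k^\nu$ such points for each $w$. The area formula now gives $\int|\det\Theta'|\le k^\nu(4\sqrt k)^\nu$, and there are at most $2^k$ maps $\Theta$.
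\end{proof}

\subsection{Conclusion of the proof}

\noindent
1. Suppose first that $|I_g||\Lambda|\le1$ for all $g$, and take $\eta_g\le2/|\Lambda|$. If $\eta_ga_*\ge1$, then
\[
(X_g)_{n_g}\le|\Lambda|^{n_g}(\eta_ga_*)^{n_g+1}\le2(\eta_g|\Lambda|)^{n_g}\,\frac1{|\Lambda|}\sum_{j\in\Lambda}a_j^{n_g+1}.
\]
The indices with $\eta_ga_*<1$ form an initial segment $\{1,\dots,p\}$, possibly empty, to which we apply Lemma \ref{lem:wedge}. Summing over the possible values of $p$, we have almost surely
\begin{equation}\label{eq:pointwise}
\prod_{g}(X_g)_{n_g}\le C\prod_g\eta_g^{n_g}\sum_{p=0}^m|\Lambda|^{n-\nu_p}\sum_{\bj\in\Lambda^{\nu_p}}Z_p\,a_\bj J_{p,\bj},
\end{equation}
where $Z_p:=\prod_{g>p}\big(|\Lambda|^{-1}\sum_{j\in\Lambda}a_j^{n_g+1}\big)$.

The quantity $J_{p,\bj}$ vanishes if $\bj$ has a repeated entry. Otherwise, we bound $Z_pa_\bj$ by its supremum over $\omega_\bj\in[-M,M]^{\nu_p}$ and integrate first with respect to $\omega_\bj$. By Hypothesis 2 and Lemma \ref{lem:area},
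\[
\E\{Z_p\,a_\bj J_{p,\bj}\}\le C\,\E\Big\{\sup_{\omega_\bj}Z_p\,a_\bj\Big\}\le C .
\]
The last bound follows from H\"older's inequality and Lemma \ref{lem:weights}, because $Z_pa_\bj$ is an average of products of at most $2n$ weights. There are $|\Lambda|^{\nu_p}$ choices of $\bj$, so the expectation of \eqref{eq:pointwise} is at most $C\prod_g(\eta_g|\Lambda|)^{n_g}$. Letting $\eta_g\downarrow|I_g|$ gives \eqref{eq:main} in this case.

\smallskip\noindent
2. We may assume that the intervals are bounded. If $|I_g||\Lambda|>1$, we divide $I_g$ into $k_g\le2|I_g||\Lambda|$ intervals $I'$ of length at most $1/|\Lambda|$. Then
\[
(X_g)_{n_g}\le k_g^{n_g-1}\sum_{I'}X_L(I')^{n_g}\le Ck_g^{n_g-1}\sum_{I'}\sum_{i=1}^{n_g}(X_L(I'))_i .
\]
We insert this bound for each long interval, expand the product, and apply step 1 to each term, increasing $L_0$ to cover the lower orders. Each long interval contributes a factor $Ck_g^{n_g}\le C(|I_g||\Lambda|)^{n_g}$. This proves Theorem \ref{thm:main}, and with it Theorem \ref{thm:minami}. \qed

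\section{Bounds on level spacing and local statistics}\label{sec:spacing}

We continue to assume Hypotheses 1 and 2.

\begin{cor}\label{cor:spacing}
Let $n\ge2$ and $L\ge L_0$. The probability that some interval of length $\delta$ contains $n$ eigenvalues of $H_L$ is at most $C|\Lambda_L|^n\delta^{n-1}$. In particular, the smallest gap in the whole spectrum of $H_L$ exceeds $s|\Lambda_L|^{-2}$ with probability at least $1-Cs$.
\end{cor}

\begin{proof}
We may assume that $\delta\le1$. There is a family of at most $C/\delta$ intervals of length $2\delta$ such that every subinterval of $[-M_1,M_1]$ of length at most $\delta$ lies in one of them. Apply Theorem \ref{thm:minami} to each.
\end{proof}

The scale $|\Lambda_L|^{-2}$ is that of the smallest gap among $|\Lambda_L|$ independent uniform points. Next, let $\xi_{L,E}(I):=X_L(E+|\Lambda_L|^{-1}I)$ be the local eigenvalue process at $E$.

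\begin{cor}\label{cor:simple}
At every energy $E$, the processes $\xi_{L,E}$ are tight, and each moment of $\xi_{L,E}(I)$ is bounded uniformly in $L$ for bounded $I$. Every limit point as $L\to\infty$ is a simple point process.
\end{cor}

\begin{proof}
The first two statements follow from Theorem \ref{thm:minami}. By lower semicontinuity, a limit point $\xi$ satisfies $\P\{\xi(I)\ge2\}\le C|I|^2$ for open intervals $I$. Covering a bounded interval by $O(1/\delta)$ open intervals of length $\delta$, and letting $\delta\to0$, shows that $\xi$ has no multiple points.
\end{proof}

Thus the multiple points allowed by the compound Poisson limits of \cite{HK,HKS} do not occur for scalar polymer models, whether or not the energy is localized.

In the localization region, Theorem \ref{thm:main} can be inserted in the standard argument of \cite{Mi,Kl1,HK,HKS}. There, $\xi_{L,E}$ is approximated by a sum of independent processes attached to subcubes of radius $[L^\alpha]$, where $0<\alpha<1$. Fix distinct energies and a bounded rescaled window at each. By Theorem \ref{thm:main}, the probability that some subcube contributes two points to these windows is $O(L^{-(1-\alpha)d})$. This is the bound that the argument requires for convergence to independent Poisson processes. By Corollary \ref{cor:simple}, the joint moments of the counts in bounded intervals then converge as well.

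\section{Minami estimates for matrix-valued models}\label{sec:matrix}

Let $A$ be a positive definite $k\times k$ matrix. On $\ell^2(\Z^d)\otimes\C^k$, consider
\begin{equation}\label{eq:matrix}
\cL\otimes A+V_\omega\otimes I\qquad\text{or}\qquad\cL\otimes I+V_\omega\otimes A .
\end{equation}
For $u_j=\chi_{\{j\}}$, the first is the matrix-valued model of \cite{HKS} and the second is Model A of \cite{NNS}. We let $X_L(I)$ count the eigenvalues of the restriction to $\ell^2(\Lambda_L)\otimes\C^k$.

\begin{thm}\label{thm:matrix}
Assume Hypotheses 1 and 2. If $A$ has simple eigenvalues, then Theorems \ref{thm:minami} and \ref{thm:main} hold for both operators in \eqref{eq:matrix}, with constants depending also on $A$. Otherwise, \eqref{eq:minami} fails for every $L$.
\end{thm}

\begin{proof}
1. Fix $\lambda_1,\dots,\lambda_m>0$. We claim that \eqref{eq:main} remains true if the $g$-th factor counts the eigenvalues of the restriction of $\cL+W+\lambda_gV_\omega$, and if $\dist(I_g,I_h)\ge\Delta$ is required only when $g\neq h$ and $\lambda_g=\lambda_h$. The constants now depend on the $\lambda_g$.

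Enlarge $M_1$ to bound all these operators, modify $\cE$ accordingly, and use $q_g=W+\lambda_gV_\omega-E_g$ throughout. The proof needs three adjustments.
\begin{enumerate}
\item In Lemma \ref{lem:finite}, order the indices by decreasing $\lambda_g$, and by increasing $E_g$ when the $\lambda_g$ agree. For large $s$ and $h>g$, the difference $q_g-q_h$ has a positive lower bound on $\{t\ge2r\}$, so \eqref{eq:order} holds. In step 5, the lower bound $s/2$ becomes $\lambda_gs/2$.
\item In Lemma \ref{lem:ell}, summation by parts gives $\sum_g\lambda_g\sum_zu_i(z)|f^0_g(z)|^2=0$, which is the same contradiction.
\item In Lemma \ref{lem:wedge}, the $g$-th block of $\partial_{\omega_j}\Psi_p$ acquires the factor $\lambda_g$. This changes only the constant in \eqref{eq:compare}. In Lemma \ref{lem:area}, $U$ becomes $\lambda_gU$.
\end{enumerate}
Everything else is unchanged, and the claim follows.

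\smallskip\noindent
2. Let $\mu_1,\dots,\mu_k$ be the eigenvalues of $A$. The operators \eqref{eq:matrix} are unitarily equivalent to $\bigoplus_\sigma\mu_\sigma(\cL+\mu_\sigma^{-1}V_\omega)$ and $\bigoplus_\sigma(\cL+\mu_\sigma V_\omega)$. If $X^\sigma$ counts the eigenvalues of the $\sigma$-th summand in an interval, then
\[
\Big(\sum_\sigma X^\sigma\Big)_{n}=\sum_{i_1+\dots+i_k=n}\frac{n!}{i_1!\cdots i_k!}\prod_\sigma(X^\sigma)_{i_\sigma}.
\]
We use this identity for each $I_g$. If the $\mu_\sigma$ are distinct, step 1 applies to every resulting product, after rescaling the intervals in the first model.

\smallskip\noindent
3. If two of the $\mu_\sigma$ agree, then two summands are identical, and $(X_L(I))_2\ge X^\sigma(I)$ for that $\sigma$. Divide an interval containing the spectrum into $s$ equal parts. Summing \eqref{eq:minami} over the parts would give $|\Lambda_L|\le C|\Lambda_L|^2/s$ for every $s$, which is false.
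\end{proof}

\end{document}
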